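\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=2pt}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\pa}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\1}{\mathbf 1}
\newcommand{\Hi}{H^{-\frac12,0}}
\newcommand{\Hh}{\dot H^{-\frac12,0}}
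\newcommand{\tr}{\operatorname{tr}}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1:}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Large data scattering for KP-II]{Large data scattering for the KP-II equation in $L^2$ and in the critical space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large time behavior of every real solution of the KP-II equation with datum in $L^2(\R^2)$. The solution approaches a free wave whose Fourier transform is corrected by an explicit phase, linear in the datum. This yields a necessary and sufficient condition for scattering, and the optimal radial localization hypothesis. We also prove that KP-II is globally well-posed in $H^{-1/2,0}(\R^2)$, and that every real datum in the critical space $\dot H^{-1/2,0}(\R^2)$, of any size, generates a global solution which scatters. The proofs rest on a family of convex conservation laws.
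\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study real solutions of the Kadomtsev--Petviashvili II equation on $\R^2$,
\be\label{kp}
\pa_tu+\pa_x^3u+3\pa_x^{-1}\pa_y^2u+6u\pa_xu=0,\qquad u(0)=u_0 .
\ee
Our aim is to describe them as $t\to\pm\infty$ without assuming that $u_0$ is small, smooth or localized.

\subsection{The KP-II equation}
Write $X=(x,y)$ and $z=(\xi,\eta)$, and let $\hat f(z)=\frac1{2\pi}\int e^{-iX\cdot z}f\,dX$. The free group $S(t)$ is the Fourier multiplier $e^{it\omega}$, where $\omega(z)=\xi^3-3\eta^2/\xi$. It satisfies $\|S(t)\|_{L^1\to L^\infty}\lesssim|t|^{-1}$ \cite{Saut}. For $\kappa\ge0$ we put
$$\|f\|_{(\kappa)}^2:=\int_{\R^2}\frac{|\hat f(z)|^2}{\max(|\xi|,2\kappa)}\,dz .$$
For $\kappa=0$ this is the norm of the scale-invariant space $\Hh$. Each $\kappa>0$ gives a norm on $\Hi=L^2+\Hh$.

Bourgain \cite{Bourgain} proved global well-posedness in $L^2$, with conservation of the norm. Isaza and Mej\'ia \cite{IM} extended global well-posedness to $H^{s,0}$, $s>-\frac1{14}$, the best range known to us. Hadac, Herr and Koch \cite{HHK} proved local well-posedness for large data in $\Hi$ and $\Hh$, and global well-posedness and scattering for small data in $\Hh$.

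\subsection{Large time behavior of KP-II solutions}
A solution \emph{scatters} in a given space if $S(-t)u(t)$ converges in that space as $t\to\pm\infty$. For arbitrary $L^2$ data, decay of the mass in certain regions was obtained in \cite{MMPP}. The closest result to ours is due to Chen \cite[Theorem 1.1]{Chen}. It gives scattering in $L^2$ for every real $u_0\in L^2$ lying in one of the spaces
\be\label{chenspaces}
L^{\frac32,4},\qquad L^{\frac43,2}_y(L^2_x),\qquad L^q_yL^p_x\quad\big(1\le p<2,\ 1\le q\le2,\ \tfrac1p+\tfrac2q\ge2\big).
\ee
Chen also constructed data with $(\log(2+|X|))^{1/2}u_0\in L^2$ which do not scatter \cite[Theorem 1.3]{Chen}. These results leave open the range between a power weight and a logarithmic weight, and the behavior of a general $L^2$ solution.

\subsection{Inverse scattering and determinants}
The scattering transform of KP-II was introduced in \cite{ABF}. It was studied in \cite{Wick} for small potentials, and in \cite{Grin,Chen} for large ones. For the defocusing Davey--Stewartson II equation, a complete $L^2$ theory is given in \cite{NRT}. The use of perturbation determinants as low regularity conservation laws comes from \cite{KVZ}, and their convexity for KdV appears in \cite{KV}.

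Quastel and Remenik \cite{QRem} connected KP-II with determinantal processes. Very recently, Quastel and Rodriguez \cite{QR} gave an Airy path integral representation of its solutions. For real $L^2$ data it expresses the nonlinear part of the solution through the logarithm of an exponential moment of a centered occupation functional \cite[Theorem 5.1]{QR}. Our Proposition \ref{propconvex} is a representation of the same kind with the sine process, and we claim no priority for this point of view. Section 5 of \cite{QR} also deals with scattering. We do not use that paper, and we have not compared our statements with that part of it in detail.

\subsection{Statement of the results}
For a real $u_0\in L^2$, $R\ge1$ and $\xi\ne0$, define
\be\label{defTheta}
\Theta_R(\xi,\eta):=\frac1\pi\int_{1<|X|<R}\frac{|\xi|\,(x\xi+y\eta)}{(x\xi+y\eta)^2+\xi^4y^2}\,u_0(X)\,dX .
\ee
This function is real and odd. Hence the multiplier $e^{i\Theta_R(D)}$ is unitary and preserves real functions.

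\begin{theorem}[Asymptotics of all $L^2$ solutions]\label{thmL2}
Let $u_0\in L^2(\R^2)$ be real, and let $u$ be the solution of \eqref{kp}. There is a unique real $u_+\in L^2$ such that
$$\lim_{t\to\pm\infty}\big\|u(t)-S(t)\,e^{i\Theta_{|t|}(D)}u_+\big\|_{L^2}=0 .$$
Moreover $\|u_+\|_{L^2}=\|u_0\|_{L^2}$, and the map $u_0\mapsto u_+$ is continuous on $L^2$. In particular, $u$ scatters in $L^2$ if and only if $e^{i\Theta_R}\hat u_+$ converges in $L^2$ as $R\to\infty$.
\end{theorem}

\begin{corollary}[Optimal localization]\label{cor}
\begin{enumerate}
\item The solution with real datum $u_0\in L^2$ scatters in $L^2$ in each of the following cases: $\jb X^{-1}u_0\in L^1$; $|\xi|^{-s}\hat u_0\in L^2$ for some $s>0$; $u_0(-X)=u_0(X)$.
\item Let $W:[0,\infty)\to[1,\infty)$ be measurable. All real data with $W(|X|)u_0\in L^2$ scatter in $L^2$ if and only if
$$\int_1^\infty\frac{dr}{r\,W(r)^2}<\infty .$$
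\item For every real $u_0\in L^2$, as $t\to\pm\infty$, we have $|\hat u(t)|\to|\hat u_+|$ in $L^2$ and $\sup_{X_0}\|u(t)\|_{L^2(|X-X_0|<1)}\to0$.
\end{enumerate}
\end{corollary}

\begin{theorem}[Large data at the critical regularity]\label{thmcrit}
\begin{enumerate}
\item For real data, \eqref{kp} is globally well-posed in $\Hi$ and in $\Hh$: the local solutions of \cite{HHK} extend to all times, depend continuously on the datum, and stay bounded in the respective space.
\item For every real $u_0\in\Hh$ there is $u_+\in\Hh$ such that
$$\lim_{t\to\pm\infty}\|u(t)-S(t)u_+\|_{\Hh}=0 .$$
\end{enumerate}
\end{theorem}

\subsection{Comments on the results}

\noindent 1. {\it Comparison with \cite{Chen}.} By H\"older's inequality, $\jb X^{-1}u_0\in L^1$ holds in each space \eqref{chenspaces}. It also holds in $L^p$ for every $p<2$, and in $L^{2,1}$. By Corollary \ref{cor} (ii), the weight $(\log(2+|X|))^\gamma$ forces scattering exactly when $\gamma>\frac12$. So the counterexample of \cite{Chen} sits at the threshold.

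\smallskip
\noindent 2. {\it The phase.} In \cite[Section 10]{Chen}, perturbations placed at widely separated scales rotate the scattering coefficient, by an amount computed from the kernel in \eqref{defTheta}. Theorem \ref{thmL2} shows that this rotation is the only obstruction to scattering.

\smallskip
\noindent 3. {\it What is not proved.} For data in $\Hi$ belonging neither to $L^2$ nor to $\Hh$, we obtain global well-posedness but no asymptotics. We do not study the injectivity or the range of $u_0\mapsto u_+$.

\subsection{Strategy of the proof}
From \cite{Chen} we quote only the theory of smooth potentials (Proposition \ref{propknown}).

\step1 {\it Convexity.} The determinant of the heat operator $\pa_y-\pa_x^2-u$ is an exponential moment for Dyson's sine process. Its logarithm is therefore nonnegative and convex in $u$. This logarithm is also the Green potential of $|a|^2$, where $a$ is the scattering coefficient. Hence $\int\Phi|a|^2$ is a convex conserved quantity for every positive superharmonic $\Phi$. Convexity turns small data bounds into large data bounds (Section \ref{secconvex}).

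\step2 {\it Rough potentials.} The lower bound on the determinant controls the resolvent. After removing an explicit holomorphic factor due to the low frequencies, we obtain uniform bounds on the eigenfunctions and compactness of the coefficients. Convexity prevents any loss of mass (Section \ref{secrough}).

\step3 {\it Asymptotics.} An exact wave packet identity gives the weak limit of the solution (Section \ref{secpacket}). The limit is strong by conservation of mass in $L^2$ (Section \ref{secL2}), and by convexity in $\Hh$ (Section \ref{seccrit}).

\medskip
\noindent{\bf Notations.} We write $k=k_1+ik_2$, $\C^+=\{k_2>0\}$ and $\dbar=\pa/\pa\bar k$. Integrals in the area measure $dA$ are over $\C^+$ unless stated otherwise. We put $\|\cdot\|_p=\|\cdot\|_{L^p}$, and $f_{\le\lambda}$ has Fourier transform $\1_{\{|z|\le\lambda\}}\hat f$. The Schatten classes are $\mathfrak S_p$, and $\det_p$ are the regularized determinants \cite[Chapter 9]{Simon}. Potentials are real unless stated otherwise.

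\section{The heat operator}

\subsection{Regular potentials}
Let $L_k:=\pa_y-\pa_x^2-2k\pa_x$, with symbol $p_k(z)=\xi^2+i\eta-2ik\xi$. The map $\zeta(k):=(-2k_2,-4k_1k_2)$ sends $\C^+$ diffeomorphically onto $\{\xi<0\}$, with Jacobian $8k_2$, and
\be\label{symbol}
p_k(\zeta(l))=4il_2(k-l).
\ee
Put $e_k(X):=e^{iX\cdot\zeta(k)}$. For a function $b$ on $\C^+$, let $\cB b$ be the real function with $\widehat{\cB b}\circ\zeta=ib$ on $\C^+$. Then
\be\label{iso}
\|\cB b\|_2^2=16\int k_2|b|^2dA,\qquad \|\cB b\|_{(\kappa)}^2=8\int\min\Big(1,\frac{k_2}\kappa\Big)|b|^2dA .
\ee
For $\kappa\ge0$ let
$$\mathsf K_\kappa(x,y):=\frac1{2\pi}\int_{-\kappa}^{\kappa}e^{isx-s^2y}ds-\1_{\{y>0\}}\frac{e^{-x^2/4y}}{\sqrt{4\pi y}} .$$
For $k_2\ge0$ let $G_k(X):=-e^{-ik_2\tilde x+k_2^2y}\,\mathsf K_{k_2}(\tilde x,y)$, where $\tilde x=x+2k_1y$. We write $G_ku$ for the operator $f\mapsto G_k*(uf)$.

\begin{proposition}[Smooth theory, from \cite{Chen}]\label{propknown}
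\begin{enumerate}
\item Convolution with $G_k$ is the multiplier $1/p_k$. The function $G_k$ is locally square integrable and bounded at infinity. On $\C^+$, $\nabla_kG_k$ is bounded, and $\dbar G_k=-\frac i{2\pi}e_k$.
\item Let $u\in C_c^\infty$, and suppose that $I-G_ku$ is invertible on $L^\infty$ for all $k\in\C^+$. (By Proposition \ref{propconvex}, this always holds.) Put
$$m(k;\cdot):=(I-G_ku)^{-1}1,\qquad a(k):=-\frac i{2\pi}\int u\,m\,\overline{e_k}\,dX .$$
Then $a$ and $m$ are bounded and $C^1$ in $k$. The function $m$ is continuous up to the real axis, and tends to $1$ uniformly as $|k|\to\infty$. Moreover $(I-G_ku)^{-1}e_k=e_k\overline m$, and
\be\label{triple}
L_km=um,\qquad \dbar m=a\,e_k\,\overline m,\qquad \|u\|_2^2=16\int k_2|a|^2dA .
\ee
\item With every $a\in C_c^\infty(\C^+)$, the inverse transform associates smooth functions $u=u[a]$ and $m$ which satisfy \eqref{triple}. They obey $\pa^\gamma u=O(\jb X^{-2})$ and $m-1=O(\jb X^{-1})$, and the $X$-derivatives of $m$ are bounded. The solution of \eqref{kp} with datum $u[a]$ is $u[ae^{it\omega\circ\zeta}]$. The set $\cA$ of these potentials is dense in real $L^2$.
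\end{enumerate}
\end{proposition}

In \cite{Chen}, part (i) is Lemma 4.1 and Step 2 of the proof of Lemma 5.2. Part (ii) is Proposition 4.6, with its proof, and Corollary 4.7. Part (iii) is Step 2 of the proof of Lemma 3.6, Proposition 3.7, Lemma 3.8 and Proposition 3.9. For the density, Step 1 of the proof of Proposition 3.10 approximates each $C_c^\infty$ potential by elements of $\cA$, pointwise and with convergence of the $L^2$ norms.

We call a potential \emph{regular} if it belongs to $C_c^\infty\cup\cA$.

\subsection{The Birman--Schwinger operator}
For $k\in\C^+$, let $\cH_k$ and $\cH_k^*$ be the spaces with norms $\||p_k|^{1/2}\hat f\|_2$ and $\||p_k|^{-1/2}\hat f\|_2$. Put
$$A_k(u):=|L_k|^{-\frac12}\,u\,L_k^{-1}|L_k|^{\frac12}\quad\text{on }L^2 .$$
Then $L_k-u:\cH_k\to\cH_k^*$ equals $I-A_k(u)$ composed with two unitary maps.

\begin{lemma}\label{lemop}
\begin{enumerate}
\item Locally uniformly in $k\in\C^+$, we have $\cH_k\subset L^4$, $L^{4/3}\subset\cH_k^*$ and $\|\pa_xf\|_{L^2+L^4}\lesssim\|f\|_{\cH_k}$. If $f\in L^4$ and $L_kf\in\cH_k^*$, then $f\in\cH_k$.
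\item $\|A_k(u)\|_{\mathfrak S_3}\lesssim\|u\|_{(k_2)}$, with an absolute constant.
\end{enumerate}
\end{lemma}

\begin{proof}
\step1 Proof of (i). With $s=\xi+k_2$ we have $p_k=s^2-k_2^2+i(\eta-2k_1\xi)$. Thus $|\{|p_k|<\tau\}|\lesssim\tau^2/k_2$, that is,
$$\big\||p_k|^{-\frac12}\big\|_{L^{4,\infty}}\lesssim k_2^{-\frac14}.$$
The embeddings follow from the Hausdorff--Young inequality in Lorentz spaces. For $\pa_xf$, split at $|\xi|=8k_2$ and use $\xi^2\lesssim|p_k|$ above this frequency. Finally, $f-L_k^{-1}L_kf$ lies in $L^4$ and has spectrum in $\{0,\zeta(k)\}$, so it vanishes.

\step2 Proof of (ii). Cwikel's inequality \cite[Chapter 4]{Simon} states that $\|f(X)g(D)\|_{\mathfrak S_{4,\infty}}\lesssim\|f\|_4\|g\|_{L^{4,\infty}}$. Applied with $f=|u|^{1/2}$, it gives $\|A_k(u)\|_{\mathfrak S_3}\lesssim k_2^{-1/2}\|u\|_2$. This handles the frequencies $|\xi|\le8k_2$ of $u$. For the others we use
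$$\|A_k(u)\|_{\mathfrak S_2}^2=\frac1{4\pi^2}\int|\hat u(z)|^2\int\frac{dz'}{|p_k(z')|\,|p_k(z'+z)|}\,dz .$$
Let $|\xi|\ge8k_2$ and $s=\xi'+k_2$. By symmetry we may restrict to $|s|\le|s+\xi|$, where $|(s+\xi)^2-k_2^2|\gtrsim(|s|+|\xi|)^2$. H\"older's inequality in $\eta'$, with exponents $\frac43$ and $4$, bounds the inner integral by
$$C\int_\R|s^2-k_2^2|^{-\frac14}(|s|+|\xi|)^{-\frac32}ds\lesssim|\xi|^{-1}.\qedhere$$
\end{proof}

In particular, $m-1\in\cH_k$ for every regular potential.

\section{Convex conservation laws}\label{secconvex}

\subsection{The determinant}
Let $u\in C_c^\infty$, possibly complex, be supported inside a square $\Lambda$ with integer vertices. Then $G_ku$ is a Hilbert--Schmidt operator on $L^2(\Lambda)$. We set $\Xi_k(u):=\det_2(I-G_ku)$.

\begin{proposition}[Positivity and convexity]\label{propconvex}
Let $k\in\C^+$. For real $u\in C_c^\infty$ we have $\Xi_k(u)\ge1$, and $E_k(u):=\log\Xi_k(u)$ is a convex function of $u$. Moreover $|\Xi_k(su)|\le\Xi_k((\Re s)u)$ for all $s\in\C$.
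\end{proposition}

\begin{proof}
After a shear we may assume $k=i\kappa$. The exponential factor in $G_k$ amounts to a conjugation, so $\Xi_k(u)=\det_2(I+\mathsf K_\kappa u)$.

Up to scaling, $\mathsf K_\kappa(x-x',y-y')$ is the extended sine kernel \cite{NF}, \cite[Section 1]{KT}. This means that there are random point configurations $\mathcal X(y)\subset\R$, of density $\kappa/\pi$, with the following property. For finitely many distinct $y_j$ and for $f_j\in C_c(\R)$, the expectation of $\prod_j\prod_{x\in\mathcal X(y_j)}(1+f_j(x))$ is the Fredholm series with kernel $\mathsf K_\kappa(x-x',y_i-y_j)f_j(x')$. Consider the centered variables
$$Z_n(u):=\frac1n\sum_{j\in\mathbb Z}\Big(\sum_{x\in\mathcal X(j/n)}u\big(x,\tfrac jn\big)-\frac\kappa\pi\int u\big(x,\tfrac jn\big)dx\Big).$$
Write $[y]:=\lfloor ny\rfloor/n$ and $f_n(X):=n(e^{u(x,[y])/n}-1)$. Let $\mathsf K^{(n)}$ have the kernel $\mathsf K_\kappa(x-x',[y]-[y'])$ on $L^2(\Lambda)$. The Fredholm series is $\det_2$ times the exponential of the diagonal integral, so
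$$\mathbb E\,e^{Z_n(u)}={\det}_2\big(I+\mathsf K^{(n)}f_n\big)\exp\Big(\frac\kappa\pi\int\big(f_n(X)-u(x,[y])\big)dX\Big).$$
The last factor tends to $1$, and $f_n\to u$ uniformly.

Also $\mathsf K^{(n)}\to\mathsf K_\kappa$ in $\mathfrak S_2$. Indeed, for $y\ne y'$ the kernels converge uniformly in $(x,x')$. Their squared $L^2(dx\,dx')$ norms are $O(|y-y'|^{-1/2})$, because $[y]>[y']$ implies $[y]-[y']\ge\frac12(y-y')$. So dominated convergence applies, and
$$\Xi_k(u)=\lim_{n\to\infty}\mathbb E\,e^{Z_n(u)} .$$
Since $Z_n$ is linear in $u$ and has mean zero, the three claims follow from the inequalities of Jensen and H\"older and from the triangle inequality.
\end{proof}

Thus $I-G_ku$ is invertible on $L^2(\Lambda)$. Since $G_k$ is locally square integrable and bounded at infinity, it is then invertible on $L^\infty(\R^2)$. Let
$$\mathcal G(k,l):=\frac2\pi\log\Big|\frac{k-\bar l}{k-l}\Big|,\qquad Q_k(u):=\int\mathcal G(k,l)\,|\hat u(\zeta(l))|^2dA(l).$$

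\begin{proposition}[Trace formula]\label{proptrace}
For $u\in C_c^\infty$ and $k\in\C^+$,
\be\label{trace}
E_k(u)=\int\mathcal G(k,l)|a(l)|^2dA(l),\qquad -\tfrac12\tr(G_ku)^2=Q_k(u).
\ee
For $k\in\R$,
\be\label{tracereal}
\int u\,(m(k;\cdot)-1)\,dX=4\int\frac{l_2|a(l)|^2}{|k-l|^2}\,dA(l).
\ee
\end{proposition}

\begin{proof}
The operator $\dbar(G_ku)$ has rank one. By Proposition \ref{propknown},
$$\dbar E_k=-\tr\Big(\big[(I-G_ku)^{-1}-I\big]\dbar(G_ku)\Big)=\frac i{2\pi}\int u(\overline m-1)\,dX .$$
As $E_k$ is real, it follows that
$$\pa_kE_k=-\frac i{2\pi}\int u(m-1)\,dX,\qquad \dbar\pa_kE_k=-\frac{ia}{2\pi}\int u\,e_k\overline m\,dX=-|a|^2 .$$
So $k\mapsto E_k$ is nonnegative and Lipschitz, with $\Delta E_k=-4|a|^2$, and its gradient tends to zero at infinity. It vanishes on $\R$, where $G_ku$ is a Volterra operator. By the Riesz decomposition, $E_k$ is the Green potential in \eqref{trace} plus a harmonic function $ck_2$. The behavior of the gradient forces $c=0$.

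The coefficient of $su$, divided by $s$, tends to $-i\hat u\circ\zeta$ locally uniformly as $s\to0$. It also converges in $L^2(k_2dA)$, since the norms agree by \eqref{triple}. Comparing the terms of order $s^2$ gives the second formula. Finally, \eqref{tracereal} is the normal derivative of the first formula on $\R$; the limit passes under the integral because $a$ is bounded.
\end{proof}

Every nonnegative superharmonic function $\Phi$ on $\C^+$ is an increasing limit of Green potentials $\int\mathcal G(k,\cdot)\,d\nu(k)$ of positive measures. Therefore
\be\label{Mphi}
\cM_\Phi(u):=\int\Phi\,|a|^2dA\quad\text{is convex on real }C_c^\infty .
\ee
This applies to $N_\kappa(u):=\|\cB a\|_{(\kappa)}^2$ for every $\kappa\ge0$, by \eqref{iso}. Since $\int_\R\mathcal G(k,l)\,dk_1=4\min(k_2,l_2)$, we have for $\kappa>0$
\be\label{Nline}
N_\kappa(u)=\frac2\kappa\int_\R E_{k_1+i\kappa}(u)\,dk_1,\qquad \|u\|_{(\kappa)}^2=\frac2\kappa\int_\R Q_{k_1+i\kappa}(u)\,dk_1 .
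\ee

\begin{lemma}[Resolvent bound]\label{lemres}
For real $u\in L^{4/3}\cap L^2$ and $k\in\C^+$, the operator $L_k-u$ is invertible, and
$$\|(L_k-u)^{-1}\|_{\cH_k^*\to\cH_k}\le C\exp\big(C\|u\|_{(k_2)}^3+Q_k(u)\big).$$
\end{lemma}

\begin{proof}
The form $Q_k$ is continuous on $L^{4/3}\cap L^2$, so we may assume $u\in C_c^\infty$. Then $A_k(u)$ and $G_ku$ have the same nonzero eigenvalues, as $BB'$ and $B'B$ do. Hence
$${\det}_3(I-A_k(u))=\Xi_k(u)\,e^{-Q_k(u)}\ge e^{-Q_k(u)}.$$
Now apply Lemma \ref{lemop} (ii) and Carleman's inequality \cite[Section XI.9]{DS},
$$\|(I-A)^{-1}\|\,|{\det}_3(I-A)|\le C\exp(C\|A\|_{\mathfrak S_3}^3).\qedhere$$
\end{proof}

\begin{lemma}[Truncation]\label{lemtrunc}
Let $u=u[a]\in\cA$ and $u_j:=\chi(X/j)u$, where $\chi\in C_c^\infty$ is real and equals $1$ near $0$. Then the coefficients $a_j$ of $u_j$ converge to $a$ in $L^2(k_2dA)$.
\end{lemma}

\begin{proof}
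We have $u_j\to u$ in $L^{4/3}\cap L^2$. By Lemma \ref{lemres}, $m_j-1=(L_k-u_j)^{-1}u_j$ converges to $m-1$ in $L^4$, locally uniformly in $k$. Let $a'$ be a weak limit point of $(a_j)$ in $L^2(k_2dA)$. Passing to the limit in $\dbar m_j=a_je_k\overline{m_j}$ gives $(a'-a)\overline m=0$. So $a'=a$, because $m\to1$ as $|X|\to\infty$. The norms converge by \eqref{triple}, so the convergence is strong.
\end{proof}

\subsection{Real spectral parameters}
For $k\in\R$ let $\cR_k:=\pa_xL_k^{-1}$. Its symbol is bounded by $|p_k|^{-1/2}\in L^{3,\infty}$, and also by $|\xi|^{-1/2}|p_k|^{-1/4}$. By \cite[Theorem 1.11]{Hor}, uniformly in $k$,
\be\label{Rbounds}
\cR_k:L^{\frac65}\to L^2,\qquad \cR_k:L^{\frac32}\to L^3,\qquad \cR_k:\Hh\to L^3 .
\ee
A direct computation gives $\frac2\pi\int_\R\|\cR_kv\|_2^2\,dk=\|v\|_{(0)}^2$. Hence
$$[v]:=\sup_{k\in\R}\|\cR_kv\|_3+\Big(\int_\R\|\cR_k^*\cR_kv\|_6^2\,dk\Big)^{\frac12}\lesssim\|v\|_{(0)} .$$
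If $\hat v\in C_c^\infty(\{\xi\ne0\})$, then $\cR_kv$ and $\cR_k^*\cR_kv$ are $O(\jb k^{-1})$ in the Schwartz space. By density and the dispersive estimate, every $v\in\Hh$ satisfies
\be\label{dispersed}
\lim_{|k|\to\infty}\|\cR_kv\|_3=0,\qquad \lim_{|t|\to\infty}[S(t)v]=0 .
\ee

The function $w_k$ in the next proof inverts the Miura map, compare \cite{KM,Pompili}.

\begin{lemma}\label{lemmiura}
Let $u,v,f\in\pa_xC_c^\infty$.
\begin{enumerate}
\item $N_0(u)<\infty$, and $N_0(u)\le4\|u\|_{(0)}^2$ if $\|u\|_{(0)}$ is below an absolute constant.
\item If $\|v\|_{(0)},\|f\|_{(0)}\le M$, $s\ge0$, and $[v]+s$ is small in terms of $M$, then
$$\big|N_0(v+sf)-\|v+sf\|_{(0)}^2\big|\lesssim_M[v]+s^3 .$$
\end{enumerate}
\end{lemma}

\begin{proof}
\step1 A formula for $N_0$. For real $k$, $m$ solves a heat equation in $y$ and equals $1$ for $y\ll0$. By the maximum principle it is bounded below by a positive constant. So $w_k:=\pa_x\log m$ belongs to $L^2\cap L^3$, and
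$$L_k\log m=u+w_k^2,\qquad w_k=\cR_k(u+w_k^2).$$
As $y\to+\infty$, we have $\int\log m\,dx\to\int(u+w_k^2)\,dX$ and $\int(m-1)\,dx\to\int um\,dX$. The two limits agree, because $\|m-1\|_{L^2_x}\to0$. Thus $\|w_k\|_2^2=\int u(m-1)\,dX$. Integrating \eqref{tracereal} in $k$ gives
$$N_0(u)=\frac2\pi\int_\R\|w_k\|_2^2\,dk .$$

\step2 Proof of (i). By \eqref{Rbounds},
$$\|w_k\|_3\le\|\cR_ku\|_3+C\|w_k\|_3^2,\qquad \|w_k\|_2\le\|\cR_ku\|_2+C\|w_k\|_3\|w_k\|_2 .$$
Suppose that $\|\cR_ku\|_3$ is small. A continuity argument along $\tau u$, $0\le\tau\le1$, gives $\|w_k\|_p\le2\|\cR_ku\|_p$ for $p=2,3$. The smallness holds for all $k$ when $u$ is small. For any $u$ it holds for large $|k|$, by \eqref{dispersed}. Since $\|w_k\|_2$ is bounded in $k$, (i) follows.

\step3 Proof of (ii). Let $u=v+sf$ and $\eps=[v]$. Write $w_k=\cR_kv+w'$, where $w'=s\cR_kf+\cR_k(w_k^2)$. By Step 2, $\|w'\|_3\lesssim\eps+s$. The quantity $q_k:=\|w_k^2\|_{6/5}$ satisfies
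$$q_k\le2\|\cR_kv\|_3\|\cR_kv\|_2+2\|w'\|_3\|w'\|_2\lesssim\eps\|\cR_kv\|_2+(\eps+s)\big(s\|\cR_kf\|_2+q_k\big).$$
After absorbing the last term, $\|q\|_{L^2(dk)}\lesssim\eps+s^2$. Expanding the square of $w_k=\cR_ku+\cR_k(w_k^2)$, we get
$$\big|\|w_k\|_2^2-\|\cR_ku\|_2^2\big|\lesssim\big(\|\cR_k^*\cR_kv\|_6+s\|\cR_kf\|_2+q_k\big)q_k .$$
It remains to integrate in $k$.
\end{proof}

\subsection{Coercivity}
We use the following elementary fact. Let $F\ge0$ be convex and finite on a dense subspace of a Banach space, and bounded near $0$. The inequality $F(u)\le\frac12F(2\varphi)+\frac12F(2u-2\varphi)$ shows that $F$ is bounded near every point of the Banach space. Hence $F$ is locally Lipschitz, and extends continuously. The same local Lipschitz constants serve for every convex $F'$ with $0\le F'\le F$.

\begin{proposition}[The conserved quantities]\label{propN}
For $\kappa>0$, $N_\kappa$ extends to a continuous convex function on real $\Hi$. Likewise $N_0$ extends to real $\Hh$. These extensions have the following properties.
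\begin{enumerate}
\item There are absolute constants $c,C,\delta>0$ such that, for all $\kappa\ge0$,
$$N_\kappa(u)\ge c\min\big(\|u\|_{(\kappa)},\|u\|_{(\kappa)}^2\big),\qquad N_\kappa(u)\le C\|u\|_{(\kappa)}^2\ \text{ if }\|u\|_{(\kappa)}\le\delta .$$
\item $N_\kappa\uparrow N_0$ on $\Hh$ as $\kappa\to0$, and $2\kappa N_\kappa\uparrow\|\cdot\|_2^2$ on $L^2$ as $\kappa\to\infty$.
\item For $\kappa>0$, $N_\kappa(u[a])=\|\cB a\|_{(\kappa)}^2$ on $\cA$, and $N_\kappa$ is conserved by all $L^2$ solutions.
\end{enumerate}
\end{proposition}

\begin{proof}
\step1 Extension. Since $2\kappa N_\kappa\le\|\cdot\|_2^2$, the function $N_\kappa$ extends to $L^2$. By Lemma \ref{lemmiura} (i), $N_0$ extends from $\pa_xC_c^\infty$ to $\Hh$. By density, $N_\kappa\le N_0$ on $L^2\cap\Hh$. Split $u\in L^2$ as $u'+u''$ at $|\xi|=2\kappa$, with $u'$ the low frequency part. Then
$$N_\kappa(u)\le\tfrac1{4\kappa}\|2u'\|_2^2+\tfrac12N_0(2u'').$$
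This gives the upper bound in (i), and hence the extension to $\Hi$.

The limits in (ii) hold on dense sets by monotone convergence, and hence everywhere by the uniform Lipschitz bounds. The first claim of (iii) follows from Lemma \ref{lemtrunc}. The flow preserves $|a|$ on $\cA$, and the second claim follows by density.

\step2 The lower bound. Let $\kappa>0$ and $u\in C_c^\infty$ with $\|u\|_{(\kappa)}=\delta$. We take $\delta$ so small that $\|A_k(u)\|\le\frac12$ when $k_2=\kappa$. For such $k$, the function $\log\Xi_k(su)=s^2Q_k(u)+\cdots$ is holomorphic for $|s|\le1$. By Proposition \ref{propconvex}, its real part is at most $E_k(u)+E_k(-u)$. By the Borel--Carath\'eodory inequality, its Taylor coefficients are at most twice this number in modulus. Thus
$$|E_k(su)-s^2Q_k(u)|\le4s^3\big(E_k(u)+E_k(-u)\big),\qquad 0\le s\le\tfrac12 .$$
By \eqref{Nline} and the upper bound, $N_\kappa(su)\ge s^2\delta^2(1-Cs)$. So $N_\kappa\ge\frac12\|\cdot\|_{(\kappa)}^2$ on a ball of absolute radius. Outside this ball, convexity and $N_\kappa(0)=0$ give linear growth. The case $\kappa=0$ follows from (ii).
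\end{proof}

\section{The direct problem for rough potentials}\label{secrough}

Fix $k_0\in\C^+$ and discs $\D_j:=\{|k-k_0|<j\rho_0\}$ with $\overline{\D_5}\subset\C^+$. Fix also $M>0$. In this section and the next, constants may depend on these choices. By Proposition \ref{propN}, a regular potential with $N_1(u)\le M$ satisfies
\be\label{apriori}
\|u\|_{(1)}+\|a\|_{L^2(\D_5)}\lesssim1 .
\ee

\subsection{The low frequency factor}
For a regular potential, $0<\lambda\le1$ and $R\ge1$, put
$$g_\lambda(k;X):=\frac1{2\pi i}\int_{|z|\le\lambda}\frac{e^{iX\cdot z}\,\hat u(z)}{\eta-2k\xi}\,dz,\qquad h_R(k):=g_{1/R}(k;0).$$
These functions are holomorphic in $k\in\C^+$, and $(\pa_y-2k\pa_x)g_\lambda=u_{\le\lambda}$. We write $h_R[u]$ when the potential must be specified. Note that $|\eta-2k\xi|\gtrsim|z|$ for $k\in\D_5$. We average in $X$ with the measure
$$d\mu_R:=R^{-2}\jb{X/R}^{-4}dX .$$

\begin{lemma}\label{lemgauge}
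Let $F\in L^2$ be supported in $\{|z|\le1\}$. For $R\ge1$, $|t|\le R$, $q\ge2$ and $k\in\D_5$,
$$\Big\|\int\frac{e^{i(X\cdot z+t\omega(z))}-\1_{\{|z|\le1/R\}}}{\eta-2k\xi}\,F(z)\,dz\Big\|_{L^q(\mu_R)}\lesssim q\,\|F\|_2 .$$
\end{lemma}

\begin{proof}
For $|z|\le1/R$ the numerator is at most $\min\big(2,|z|(|X|+4R/|\cos\theta|)\big)$, where $\theta$ is the argument of $z$. By the Cauchy--Schwarz inequality this part is $O\big((1+\log\jb{X/R})\|F\|_2\big)$, and $\|1+\log\jb{X/R}\|_{L^q(\mu_R)}\lesssim q$. For the other part let $\frac1p=\frac12-\frac1q$. The Hausdorff--Young inequality bounds its norm in $L^q(dX)$ by
$$C\|F\|_2\,\big\||z|^{-1}\big\|_{L^p(|z|>1/R)}\lesssim q^{\frac12}R^{\frac2q}\|F\|_2.\qedhere$$
\end{proof}

\subsection{Bounds on the eigenfunctions}

\begin{proposition}\label{proplocal}
There is $\eps_0>0$ with the following property. Let $u$ be regular with $N_1(u)\le M$. Let $0<\lambda\le1$ and $R\ge1/\lambda$, and let $h$ be holomorphic in $\C^+$. Suppose that, for some $\eps\le\eps_0$,
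\be\label{hyplocal}
\|u_{\le\lambda}\|_2\le\eps,\qquad \sup_{k\in\D_5}\|g_\lambda(k;\cdot)-h(k)\|_{L^q(\mu_R)}\le\eps q\quad\text{for all }q\ge2 .
\ee
Then $\tilde m:=e^{-h}m$ satisfies the following.
\begin{enumerate}
\item On $\D_2\times\R^2$ we have $|\tilde m|\le B(X)Y(k)$ and $|\pa_x\tilde m|\le B'(X)Y(k)$, where
$$\|B\|_{L^{7/2}(\mu_R)}+\|B'\|_{L^{7/4}(\mu_R)}\lesssim1,\qquad \|Y\|_{L^q(\D_5)}\lesssim_q1\quad(q<\infty).$$
\item $\big\|\int_{\D_2}|\tilde m-1|\,dA\big\|_{L^3(\mu_R)}\to0$ as $\eps+(\lambda R)^{-1}\to0$, uniformly in all the data.
\end{enumerate}
\end{proposition}

\begin{proof}
\step1 Removing the low frequencies. Let $k\in\D_4$ and $g=g_\lambda$, and write $m=e^g(1+f)$. A computation gives $(L_k-u-\mathcal E)f=\sigma$, where
$$\mathcal E:=2g_x\pa_x+g_{xx}+g_x^2-u_{\le\lambda},\qquad \sigma:=u-u_{\le\lambda}+g_{xx}+g_x^2 .$$
By Bernstein's inequality, $g_x$ and $g_{xx}$ are $O(\eps)$ in $L^2\cap L^\infty$. Lemma \ref{lemop} (i) then gives $\|\mathcal E\|_{\cH_k\to\cH_k^*}\lesssim\eps$.

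We check that $f\in\cH_k$. Since $u\in L^{6/5}\cap L^2$, we have $\hat u\in L^6$, so $g\in L^4\cap L^\infty$ and $\sigma\in\cH_k^*$. As $m-1\in\cH_k$, it follows that $f\in L^4$ and $f_x\in L^2+L^4$. Hence $L_kf\in\cH_k^*$, and Lemma \ref{lemop} (i) applies.

Let $d\nu:=\1_{\D_5}|\hat u\circ\zeta|^2dA$. This measure has bounded mass by \eqref{apriori}. By \eqref{symbol}, $|p_k(z)|\gtrsim|z|$ outside $\zeta(\D_5)$. Also $\mathcal G(k,l)\lesssim\min(1,l_2)$ outside $\D_5$. Therefore
$$\|\sigma\|_{\cH_k^*}^2\lesssim\lambda^{-1}+\int\frac{d\nu(l)}{|k-l|},\qquad Q_k(u)\lesssim1+\int\frac{d\nu(l)}{|k-l|^{1/2}} .$$

\step2 Good circles. For $0<\rho<4\rho_0$ let $C_\rho:=\{|k-k_0|=\rho\}$ and
$$\gamma(\rho):=\int\big||l-k_0|-\rho\big|^{-\frac12}d\nu(l).$$
Then $\int_0^{4\rho_0}\gamma\,d\rho\lesssim1$. Step 1 gives
$$\sup_{k\in C_\rho}Q_k(u)\lesssim1+\gamma(\rho),\qquad \int_{C_\rho}\|\sigma\|_{\cH_k^*}^2|dk|\lesssim\lambda^{-1}+\gamma(\rho).$$
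Suppose that $\gamma(\rho)\le\Gamma$ and that $\eps$ is small in terms of $\Gamma$. Lemma \ref{lemres} and a Neumann series give $\int_{C_\rho}\|f\|_{\cH_k}^2|dk|\lesssim_\Gamma\lambda^{-1}$. Since $d\mu_R\le R^{-2}dX$, we deduce
$$\int_{C_\rho}\big(\|f\|_{L^4(\mu_R)}^2+\|f_x\|_{L^2(\mu_R)}^2\big)|dk|\lesssim_\Gamma(\lambda R)^{-1}.$$
Expanding the exponential, \eqref{hyplocal} gives $\|e^{g-h}-1\|_{L^{28}(\mu_R)}\lesssim\eps$. Now $\tilde m=e^{g-h}(1+f)$, so H\"older's inequality yields
\be\label{circle}
\int_{C_\rho}\big(\|\tilde m-1\|_{L^{7/2}(\mu_R)}^2+\|\pa_x\tilde m\|_{L^{7/4}(\mu_R)}^2\big)|dk|\lesssim_\Gamma\eps^2+(\lambda R)^{-1}.
\ee

\step3 Proof of (i). Let
$$Y(k):=\exp\Big(\frac1\pi\int_{\D_5}\frac{|a(l)|}{|k-l|}\,dA(l)\Big).$$
By \eqref{apriori} and Trudinger's inequality, $Y$ is bounded in every $L^q(\D_5)$, $q<\infty$. Choose $\rho\in(3\rho_0,4\rho_0)$ with $\gamma(\rho)+\int_{C_\rho}Y^2|dk|\lesssim1$. This fixes $\Gamma$ in Step 2, and hence $\eps_0$.

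For fixed $X$, both $\phi=\tilde m$ and $\phi=\pa_x\tilde m+k\tilde m$ solve
$$\dbar\phi=ae^{-2i\Im h}e_k\overline\phi .$$
By the similarity principle \cite{Vekua}, $\phi=e^\Sigma F$ on $\D_5$, with $F$ holomorphic and $|\Sigma|\le\log Y$. Here $\Sigma$ is the Cauchy transform of $\1_{\D_5}\dbar\phi/\phi$. Cauchy's formula for $F$ gives
$$|\phi(k)|\lesssim Y(k)\int_{C_\rho}Y|\phi|\,|dl|,\qquad k\in\D_2 .$$
Now (i) follows from \eqref{circle} and the inequalities of Minkowski and Cauchy--Schwarz.

\step4 Proof of (ii). We integrate $\|\tilde m-1\|_{L^3(\mu_R)}$ over $\D_2$ in polar coordinates. The radii with $\gamma(\rho)>\Gamma$ have measure $O(\Gamma^{-1})$. By (i), they contribute $O(\Gamma^{-1/2})$. By \eqref{circle}, the other radii contribute $O_\Gamma(\eps+(\lambda R)^{-1/2})$. Take $\Gamma$ large first, and then $\eps+(\lambda R)^{-1}$ small.
\end{proof}

\subsection{Compactness of the coefficients}
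The \emph{normalized coefficient} of a regular potential is
$$\tilde a:=a\,e^{-2i\Im h_1}.$$

\begin{proposition}[Nonlinear Plancherel identity]\label{propcompact}
Let $u_n$ be regular, with $u_n\to u_0$ in $\Hi$. Then a subsequence of $(\tilde a_n)$ converges in $L^2(\min(1,k_2)dA)$. Its limit $b$ satisfies $\|\cB b\|_2=\|u_0\|_2$ if $u_0\in L^2$, and $\|\cB b\|_{(0)}^2=N_0(u_0)$ if $u_0\in\Hh$.
\end{proposition}

\begin{proof}
In Lemma \ref{lemtrunc} we also have $h_1[u_j]\to h_1[u]$ locally uniformly, since $\hat u_j\to\hat u$ in $L^4$. We may therefore assume $u_n\in C_c^\infty$.

\step1 Local compactness. Choose $\varphi\in C_c^\infty$ with $\|u_0-\varphi\|_{(1)}<\tau$, where $\tau$ is small. For large $n$ put $U=u_n$, $V=u_n-\varphi$ and $\check V(X)=V(-X)$. We use the two-potential identity, as in \cite[Section 10]{Chen}. The resolvent identity gives
$$a_U-a_V=-\frac i{2\pi}\int\varphi\,m_U\,\big(I-G_k(-\cdot)V\big)^{-1}\overline{e_k}\,dX .$$
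By reflection and Proposition \ref{propknown} (ii), the last factor equals $\overline{e_k(X)\,m_{\check V}(k;-X)}$. Moreover $h_1[\check V]=-h_1[V]=h_1[\varphi]-h_1[U]$. Writing $m^\circ:=e^{-h_1}m$ for each potential, we obtain
\be\label{twopot}
\tilde a_U=e^{-2i\Im h_1[U]}a_V-\frac i{2\pi}\,e^{\overline{h_1[\varphi]}}\int\varphi\,\overline{e_k}\;m_U^\circ(k;X)\,\overline{m_{\check V}^\circ(k;-X)}\,dX .
\ee
By Proposition \ref{propN} (i), the first term is $O(\tau)$ in $L^2(\D_1)$.

Since $(u_n)$ converges, $N_1(U)$ and $N_1(\check V)$ are bounded. Also $\|U_{\le\lambda}\|_2+\|\check V_{\le\lambda}\|_2\to0$ as $\lambda\to0$, uniformly in $n$. By Lemma \ref{lemgauge} with $t=0$, Proposition \ref{proplocal} applies to $U$ and to $\check V$ with a fixed $\lambda$, $R=1/\lambda$ and $h=h_R$. The difference $h_R-h_1$ is bounded on $\D_5$, uniformly in $n$. Hence, on $\D_2$,
$$|m^\circ|\lesssim BY,\qquad |\dbar m^\circ|\lesssim|a|BY .$$
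The Calder\'on--Zygmund estimate gives $\|m^\circ(\cdot;X)\|_{W^{1,p}(\D_1)}\lesssim_pB(X)$ for $1<p<2$. So the second term of \eqref{twopot} is bounded in $W^{1,3/2}(\D_1)$, uniformly in $n$. It is therefore precompact in $L^2(\D_1)$. As $\tau$ and the disc are arbitrary, $(\tilde a_n)$ is precompact in $L^2_{\rm loc}(\C^+)$.

\step2 Tightness. Let $\Phi:=\min(1,k_2)$, and consider the superharmonic functions
$$\Phi_j':=\min\Big(\Phi,\frac1j\Big),\qquad \Phi_j:=\min\Big(\Phi,\,j\Im\frac{-1}{k+i}\Big).$$
By \eqref{Mphi}, the functionals $\cM_{\Phi_j'}$, $\cM_{\Phi_j}$ and $\cM_\Phi$ are convex, and they lie between $0$ and $N_1$. So they are Lipschitz near $u_0$ in $\Hi$, uniformly in $j$. At each fixed $C_c^\infty$ potential, $\cM_{\Phi_j'}\to0$ and $\cM_{\Phi_j}\to\cM_\Phi$. Therefore
$$\lim_{j\to\infty}\limsup_{n\to\infty}\int(\Phi_j'+\Phi-\Phi_j)\,|a_n|^2dA=0 .$$
This weight is at least $\Phi/2$ outside the compact set $\{k_2\ge1/j,\ |k+i|\le2j^2\}$. Together with Step 1, this gives a subsequence which converges to some $b$ in $L^2(\Phi\,dA)$.

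It follows that $N_\kappa(u_0)=\|\cB b\|_{(\kappa)}^2$ for all $\kappa>0$. We conclude by Proposition \ref{propN} (ii).
\end{proof}

\section{Wave packets and weak asymptotics}\label{secpacket}

For a solution $u$ and $|t|\ge1$, let $\lambda:=|t|^{-2/3}$ and
$$\eps_u(t):=|t|^{-\frac16}+\|u(0)_{\le\lambda}\|_2+\|u(t)_{\le\lambda}\|_2+\int_{|z|\le\lambda}\frac{|\hat u(t,z)-e^{it\omega}\hat u(0,z)|}{|z|}\,dz .$$
We also write $F_u(t,k):=e^{-it\omega(\zeta(k))}\hat u(t,\zeta(k))$.

Testing by wave packets goes back to \cite{IT}. The idea of pairing the heat equation with a packet in $(k,X)$ is taken from \cite[Section 9]{Chen}. The packets below are chosen so that the resulting identity is exact.

\begin{proposition}\label{proppacket}
Let $u(0)=u[a]\in\cA$ with $N_1(u(0))\le M$. Let $c\in C_c^\infty(\D_1)$ satisfy $|\nabla^jc|\le|t|^{j/2}$ for $0\le j\le10$. Then
$$\int c\,\Big(F_u(t,\cdot)-ia\,e^{-2i\Im h_{|t|}[u(0)]}\Big)dA\longrightarrow0\quad\text{as }\eps_u(t)\to0,$$
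uniformly in $u$ and $c$.
\end{proposition}

\begin{proof}
Let $R=|t|$, $h=h_R[u(0)]$ and $a^\sharp=ae^{-2i\Im h}$. Let $m$ be the eigenfunction of $u(t)$, and put $\tilde m=e^{-h}m$. We apply Lemma \ref{lemgauge} with $F=\1_{\{|z|\le\lambda\}}\hat u(0)$. Together with the last term of $\eps_u(t)$, it shows that $u(t)$ satisfies \eqref{hyplocal} with $\eps\lesssim\eps_u(t)$. Also $(\lambda R)^{-1}\le\eps_u(t)^2$. So Proposition \ref{proplocal} applies. With $P(k;X):=e^{it\omega(\zeta(k))}e_k(X)$, we have
$$L_k\tilde m=u(t)\tilde m,\qquad \dbar\tilde m=a^\sharp P\overline{\tilde m}.$$

\step1 An exact identity. Fix a real $\beta\in C_c^\infty((-1,1))$ with $\beta(0)=1$. Let $r=|t|^{-1/2}$, and define
\begin{align*}
T_1(k,X)&:=-\frac1{\pi r^2}\int c(l)\,\beta'\Big(\frac{|k-l|^2}{r^2}\Big)\overline{P(l;X)}\,dA(l),\\
T_2(k,X)&:=\frac{4i}\pi\int c(l)\,l_2\,\beta\Big(\frac{|k-l|^2}{r^2}\Big)\overline{P(l;X)}\,dA(l).
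\end{align*}
These are Schwartz functions of $X$, supported in $k\in\D_{3/2}$ when $|t|$ is large. By \eqref{symbol}, the transpose of $L_k$ multiplies $\overline{P(l;\cdot)}$ by $4il_2(k-l)$. Hence $L_k^TT_1=-\dbar T_2$. Integrating by parts in $X$ and then in $k$ gives
$$\iint u(t)\,\tilde m\,T_1\,dA\,dX=\iint a^\sharp P\,\overline{\tilde m}\,T_2\,dA\,dX .$$
We have $\int T_1\,dA(k)=\int c\overline P\,dA$. By Fourier inversion, $\int PT_2\,dX=2\pi i\,c(k)$. Therefore, with $H:=\int(\tilde m-1)T_1\,dA(k)$,
\be\label{exact}
2\pi\int c\,(F_u-ia^\sharp)\,dA=\iint a^\sharp P\,\overline{(\tilde m-1)}\,T_2\,dA\,dX-\int u(t)H\,dX .
\ee

\step2 Size of the packets. The group velocity
$$v(k):=-\nabla\omega(\zeta(k))=(-12|k|^2,12k_1)$$
is a diffeomorphism from $\C^+$ onto its image. Substitute $l=k+rl'$ in $T_1$ and $T_2$, and let $d:=r|X-tv(k)|$. In the variable $l'$, the amplitudes have bounded derivatives up to order ten, apart from the powers of $r$. The phase has gradient $\gtrsim d$ when $d$ is large, and its derivatives are $O(1+d)$. Ten integrations by parts give
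$$|T_2|+r^2|T_1|+r^2|\pa_xT_1|\lesssim\Omega(k,X):=\1_{\D_{3/2}}(k)\,r^2\jb d^{-10}.$$
Moreover,
\be\label{marginals}
\int\Omega\,dX\lesssim1,\qquad \int\Omega\,dA\lesssim t^{-2}\jb{X/t}^{-4}.
\ee
Thus the marginals of the measure $\Omega\,dA\,dX$ are dominated by $dA$ and by $\mu_R$.

\step3 The eigenfunction on the packets. Let $k\in\D_{3/2}$ and $0<\delta<\rho_0/2$. We average the Cauchy--Pompeiu formula over the circles about $k$ with radii in $(\delta/2,\delta)$. With Proposition \ref{proplocal} (i), this gives
$$|\tilde m(k;X)-1|\lesssim\delta^{-2}\int_{\D_2}|\tilde m(l;X)-1|\,dA(l)+B(X)\int_{|l-k|<\delta}\frac{|a(l)|Y(l)}{|k-l|}\,dA(l).$$
The function $|a|Y$ is bounded in $L^{21/11}(\D_2)$. By Young's inequality, the last integral is $O(\delta^{1/21})$ in $L^{21}(\D_{3/2})$. Now use \eqref{marginals}, H\"older's inequality with $\frac13=\frac27+\frac1{21}$, and Proposition \ref{proplocal} (ii). Taking $\delta$ small first, we find
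$$\theta:=\|\tilde m-1\|_{L^3(\Omega)}\longrightarrow0\quad\text{as }\eps_u(t)\to0 .$$
In the same way, $\|\pa_x\tilde m\|_{L^{3/2}(\Omega)}\lesssim\|B'\|_{L^{7/4}(\mu_R)}\|Y\|_{L^{21/2}(\D_5)}\lesssim1$.

\step4 Conclusion. By \eqref{apriori} and \eqref{marginals}, the first term on the right of \eqref{exact} is $O(\theta)$. For the second one, H\"older's inequality in $k$ and \eqref{marginals} give
$$\|H\|_2\lesssim\theta,\qquad \|H\|_3\lesssim|t|^{-\frac13}\theta,\qquad \|\pa_xH\|_{3/2}\lesssim|t|^{\frac13}.$$
The Hilbert transform in $x$ is bounded on $L^{3/2}$, so
$$\int|\xi|\,|\hat H|^2dz\lesssim\|H\|_3\|\pa_xH\|_{3/2}\lesssim\theta .$$
Thus $\big|\int u(t)H\,dX\big|\lesssim\theta^{1/2}\|u(t)\|_{(1)}$. The last norm is bounded, because $N_1$ is conserved.
\end{proof}

For $u_0\in\Hi$ and $R\ge1$, define on $\C^+$
$$\vartheta_R(k):=2\Im(h_1-h_R)(k)=-\frac1\pi\Re\int_{1/R<|z|\le1}\frac{\hat u_0(z)}{\eta-2k\xi}\,dz .$$
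All the derivatives of $\vartheta_R$ are $O(\sqrt{\log R})$ on compact sets. We regard a phase on $\C^+$ also as an odd function of the frequency, through $\zeta$.

\begin{corollary}\label{corweak}
Let $u_n$ be solutions with data in $\cA$, such that $u_n(t)\to u(t)$ in $\Hi$ for every $t$. Assume that
\be\label{hypeps}
\lim_{|t|\to\infty}\limsup_{n\to\infty}\eps_{u_n}(t)=0 .
\ee
Let $b$ be a limit of the normalized coefficients of $u_n(0)$, as in Proposition \ref{propcompact}, and let $\vartheta_R$ be the phase of $u(0)$. Then $e^{-i\vartheta_{|t|}}F_u(t,\cdot)\to ib$ in $\mathcal D'(\C^+)$ as $t\to\pm\infty$.
\end{corollary}

\begin{proof}
By a partition of unity, it suffices to test against $c_0\in C_c^\infty(\D_1)$. Apply Proposition \ref{proppacket} to $u_n$, with $c$ a fixed multiple of $c_0e^{-i\vartheta_{|t|}}$. For fixed $t$, the function $a_ne^{-2i\Im h_{|t|}[u_n(0)]}$ converges to $be^{i\vartheta_{|t|}}$ in $L^2(\D_1)$ along the subsequence. Let $n\to\infty$, and then $|t|\to\infty$.
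\end{proof}

\section{Proof of Theorem \ref{thmL2} and Corollary \ref{cor}}\label{secL2}

\begin{proof}[Proof of Theorem \ref{thmL2}]
\step1 Asymptotics. Take $u_n(0)\in\cA$ converging to $u_0$ in $L^2$. Then $u_n(t)\to u(t)$ in $L^2$ for every $t$. By Duhamel's formula and conservation of mass, every $L^2$ solution $v$ satisfies
\be\label{lowfreq}
|\hat v(t,z)-e^{it\omega}\hat v(0,z)|\le|t|\,|\xi|\,\|v(0)\|_2^2 .
\ee
(This holds on $\cA$, and in general by density.) Hence
$$\limsup_{n\to\infty}\eps_{u_n}(t)\lesssim|t|^{-\frac16}+\|(u_0)_{\le\lambda}\|_2+|t|\lambda^2\|u_0\|_2^2 .$$
The right-hand side tends to zero, since $|t|\lambda^2=|t|^{-1/3}$. By Corollary \ref{corweak}, $e^{-i\vartheta_{|t|}(D)}S(-t)u(t)$ converges weakly to $\cB b$ in $L^2$. Its norm is $\|u_0\|_2$, which equals $\|\cB b\|_2$ by Proposition \ref{propcompact}. So the convergence is strong.

\step2 The phase in physical variables. Fix $k\in\C^+$. The fundamental solution of $\pa_y-2k\pa_x$ which decays at infinity is
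$$G^\infty_k(X)=\frac i{2\pi(x+2ky)}.$$
For $(\xi,\eta)=\zeta(k)$ we have $2k=\eta/\xi-i\xi$. So \eqref{defTheta} reads
\be\label{Thetak}
\Theta_R=2\Im\int_{1<|X|<R}G_k^\infty(-X)\,u_0\,dX=-\frac1\pi\Re\int_{1<|X|<R}\frac{u_0\,dX}{x+2ky}.
\ee
On the other hand, $h_1-h_R=\int\big(K(X)-R^{-1}K(X/R)\big)u_0\,dX$, where $K$ is the bounded function
$$K(X):=\frac1{4\pi^2i}\int_{|z|\le1}\frac{e^{-iX\cdot z}}{\eta-2k\xi}\,dz .$$
The function $K^0(X):=K(X)-\1_{\{|X|>1\}}G_k^\infty(-X)$ belongs to $L^2$. Indeed, replacing the sharp frequency cutoff by a smooth one changes $K$ by an $L^2$ function, after which $K^0$ is bounded and rapidly decaying. Thus
$$\vartheta_R-\Theta_R=2\Im\int K^0u_0\,dX-2\Im\int R^{-1}K^0(X/R)\,u_0\,dX .$$
Call the first term $\Theta_*(k)$. The second term tends to zero as $R\to\infty$, since $R^{-1}K^0(\cdot/R)$ tends weakly to zero in $L^2$. By dominated convergence, the asymptotic formula holds with
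$$u_+:=e^{i\Theta_*(D)}\cB b .$$
This formula determines $u_+$, and hence $b$.

\step3 Continuity. Let $u_0^j\to u_0$ in $L^2$, with associated coefficients $b_j$. Choose $v_j\in\cA$ within $1/j$ of $u_0^j$ in $L^2$, whose normalized coefficient is within $1/j$ of $b_j$ in $L^2(\min(1,k_2)dA)$. Apply Proposition \ref{propcompact} and Step 1 to $(v_j)$. By uniqueness of $b$, we get $b_j\to b$ in this weighted space. Since $\|\cB b_j\|_2\to\|\cB b\|_2$, it follows that $\cB b_j\to\cB b$ in $L^2$. The phases $\Theta_*$ converge pointwise, so $u_+^j\to u_+$ in $L^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
\step1 Proof of (i). It suffices that $\Theta_R$ converge pointwise. The kernel in \eqref{Thetak} is odd and $O_k(|X|^{-1})$, which settles the first and third cases. In the second case $\int_{|z|\le1}|\hat u_0|\,|z|^{-1}dz<\infty$. Then $\vartheta_R$ converges, and so does $\Theta_R$.

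\step2 Proof of (ii). If the integral is finite, then $\jb X^{-1}u_0\in L^1$ by the Cauchy--Schwarz inequality. If it is infinite, duality provides $\phi\ge0$, supported in $[1,\infty)$, with
$$\int W^2\phi^2\,r\,dr<\infty,\qquad \int\phi\,dr=\infty .$$
Take $u_0=\phi(|X|)\,x/|X|$. By \eqref{Thetak} and a residue computation,
$$\Theta_R=\Theta^0\int_1^R\phi\,dr,\qquad \Theta^0(k)=-2\Re\frac1{1-2ik}\ne0\quad(k\in\C^+).$$
If the solution scattered, $e^{is\Theta^0}\hat u_+$ would converge in $L^2$ as $s\to\infty$. Then $(e^{is\Theta^0}-1)\hat u_+=0$ for every $s$, so $u_+=0$. This contradicts $\|u_+\|_2=\|u_0\|_2>0$.

\step3 Proof of (iii). The first claim is immediate from Theorem \ref{thmL2}. For $\hat\varphi\in C_c^\infty(\{\xi\ne0\})$, the derivatives of $\Theta_R$ on the support of $\hat\varphi$ are $O(\sqrt{\log R})$. Hence
$$\|e^{i\Theta_R(D)}\varphi\|_1\lesssim\|e^{i\Theta_R}\hat\varphi\|_{H^2}\lesssim\log(2R).$$
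The dispersive estimate gives $\|S(t)e^{i\Theta_{|t|}(D)}\varphi\|_\infty\to0$. Approximating $u_+$ in $L^2$ by such $\varphi$ proves the second claim.
\end{proof}

\section{Proof of Theorem \ref{thmcrit}}\label{seccrit}

We use the following local result \cite[Theorem 1.2]{HHK}. There is $\delta_1>0$ such that, for every $R$, there is $T>0$ with this property. Each datum $v+w$ with $\|v\|_{(0)}<\delta_1$ and $\|w\|_2<R$ generates a solution in $C([-T,T];\Hi)$. This solution is unique in the space $Z^{-1/2}$ of \cite{HHK}, and depends continuously on the datum. The same holds in $\Hh$, with the same $T$, for those data which belong to $\Hh$.

By persistence of regularity \cite[Remark 4]{HHK} and uniqueness of smooth solutions, this flow agrees with Bourgain's for smooth data. By continuity, the two flows agree for $L^2$ data.

\step1 Global well-posedness. Let $u_0\in\Hi$. As $\kappa\to\infty$ we have $\|u_0\|_{(\kappa)}\to0$, and hence $N_\kappa(u_0)\to0$. So for some $\kappa$ the datum lies in the open set
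$$\mathcal O:=\{N_\kappa<c\min(\delta_1,\delta_1^2)\},$$
with $c$ as in Proposition \ref{propN} (i). On $\mathcal O$ we have $\|u\|_{(\kappa)}<\delta_1$. Splitting at $|\xi|=2\kappa$, we see that the local result applies on $\mathcal O$ with $R=\sqrt{2\kappa}\,\delta_1$, and thus with a fixed $T$.

By Proposition \ref{propN} (iii) and density, the local flow conserves every $N_{\kappa'}$, $\kappa'>0$. In particular it preserves $\mathcal O$, and it can be iterated indefinitely. For data in $\Hh$ it also conserves $N_0$, by Proposition \ref{propN} (ii). The uniform bounds follow from Proposition \ref{propN} (i). This proves (i).

\step2 Weak scattering. Let $u_0\in\Hh$. Take solutions $v_n$ whose data belong to $L^2\cap\Hh$ and converge to $u_0$ in $\Hh$. By Step 1, $\|v_n(t)\|_{(0)}$ is bounded uniformly in $n$ and $t$. The Cauchy--Schwarz inequality gives
\be\label{lowcrit}
\|f_{\le\lambda}\|_2+\int_{|z|\le\lambda}\frac{|\hat f|}{|z|}\,dz\lesssim\lambda^{\frac12}\|f\|_{(0)} .
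\ee
Hence $\eps_{v_n}(t)\lesssim|t|^{-1/6}$, uniformly in $n$.

The quantity $\eps_v(t)$ depends continuously on $v(0)\in L^2$, locally uniformly in $t$. To see this, use \eqref{lowfreq} near $z=0$ and the continuity of the flow elsewhere. We can therefore choose $u_n(0)\in\cA$ within $1/n$ of $v_n(0)$ in $L^2$, such that
$$\eps_{u_n}(t)\le\eps_{v_n}(t)+\tfrac1n\qquad\text{for }1\le|t|\le n .$$
Then \eqref{hypeps} holds, and $u_n(t)\to u(t)$ in $\Hi$ by Step 1.

By \eqref{lowcrit}, $\vartheta_R$ converges locally uniformly to a limit $\vartheta_\infty$. Put $u_+:=e^{i\vartheta_\infty(D)}\cB b$. Corollary \ref{corweak} and Proposition \ref{propcompact} give, as $t\to\pm\infty$,
\be\label{weakcrit}
S(-t)u(t)\rightharpoonup u_+\ \text{ in }\Hh,\qquad \|u_+\|_{(0)}^2=N_0(u_0).
\ee

\step3 Strong scattering. Let $v:=S(t)u_+$ and $f:=u(t)-v$. Both are bounded in $\Hh$. As $t\to\pm\infty$, we have $[v]\to0$ by \eqref{dispersed}. By \eqref{weakcrit}, the scalar product of $v$ and $f$ in $\Hh$ tends to zero.

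Lemma \ref{lemmiura} (ii) extends to $\Hh$ by continuity. For a small fixed $s>0$ it gives
$$N_0(v)=\|u_+\|_{(0)}^2+o(1),\qquad N_0(v+sf)\ge\|u_+\|_{(0)}^2+s^2\|f\|_{(0)}^2-Cs^3-o(1).$$
On the other hand, by convexity, conservation of $N_0$ and \eqref{weakcrit},
$$N_0(v+sf)\le(1-s)N_0(v)+sN_0(u(t))=\|u_+\|_{(0)}^2+o(1).$$
Therefore $\limsup_{|t|\to\infty}\|f\|_{(0)}^2\le Cs$. Letting $s\to0$ proves (ii). \qed

\end{document}
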